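\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{{\bf Theorem}}[section]
\newtheorem{lem}[thm]{{\bf Lemma}}
\newtheorem{cor}[thm]{{\bf Corollary}}
\newtheorem{prop}[thm]{{\bf Proposition}}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\ent}{\mathrm{ent}}
\newcommand{\flux}{\mathrm{flux}}
\newcommand{\hg}{\mathrm{hg}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Minimal translation lengths and homology]{Minimal translation lengths of pseudo-Anosovs on the curve graph and the homology of their mapping tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L(k,g)$ be the least asymptotic translation length on the curve graph among the pseudo-Anosovs of a closed surface of genus $g$ that fix a $k$-dimensional subspace of the first homology. We prove that
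$$L(k,g)\asymp \frac{k+1}{g^2},$$
with constants independent of $g\ge 2$ and $0\le k\le 2g$. This settles the curve graph version of a question of Ellenberg, and improves both the lower and the upper bound of Baik, Kim and Wu. The upper bound is attained by monodromies of fibrations on cyclic covers of two fixed hyperbolic $3$-manifolds. These monodromies also have entropy of the least possible order. The lower bound comes from a stronger inequality: if a pseudo-Anosov in genus $g$ has translation length $\ell$, then its mapping torus has Heegaard genus at most $1+15000(g-1)^2\ell$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Minimal translation lengths of pseudo-Anosovs}

Let $\varSigma_g$ be a closed oriented surface of genus $g\ge2$, with mapping class group $\Mod(\varSigma_g)$. The vertices of the {\it curve graph} are the isotopy classes of essential simple closed curves on $\varSigma_g$. Two of them are joined by an edge of length $1$ when they have disjoint representatives. Writing $d_{\mathcal C}$ for the distance, we define the {\it (asymptotic) translation length} of $\phi\in\Mod(\varSigma_g)$ by
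$$\ell(\phi)=\lim_{j\to\infty}\frac{d_{\mathcal C}(\alpha,\phi^j(\alpha))}{j}=\inf_{j\ge1}\frac{d_{\mathcal C}(\alpha,\phi^j(\alpha))}{j}.$$
It does not depend on the curve $\alpha$. Masur and Minsky \cite{MM} proved that the curve graph is Gromov hyperbolic, and that $\ell(\phi)>0$ exactly when $\phi$ is pseudo-Anosov. Such a $\phi$ also has a dilatation $\lambda(\phi)$, and its {\it entropy} $\ent(\phi)=\log\lambda(\phi)$ is its translation length on Teichm\"uller space.

We write $A\asymp B$ if $A/B$ lies between two universal positive constants. Over all pseudo-Anosovs on $\varSigma_g$, the least entropy is $\asymp 1/g$ by Penner \cite{Penner}, and the least translation length is $\asymp 1/g^2$ by Gadre and Tsai \cite{GT}. Both minima grow by a factor of order $g$ when $\phi$ is required to act trivially on homology. In the Torelli group the least entropy is $\asymp1$ by Farb, Leininger and Margalit \cite{FLM1}, and the least translation length is $\asymp 1/g$ by Baik and Shin \cite{BS}.

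\subsection{Question by Ellenberg and its curve graph version}

Let $\kappa(\phi)$ be the dimension of the subspace of $H_1(\varSigma_g;\R)$ fixed by $\phi$. The mapping torus $\T(\phi)$ then has first Betti number $\kappa(\phi)+1$. Ellenberg asked how the least entropy varies between the two extreme cases above. Agol, Leininger and Margalit \cite{ALM} answered this:
\begin{equation}\label{eq_ALM}
\min\{\ent(\phi)\mid \phi\in\Mod(\varSigma_g)\text{ pseudo-Anosov},\ \kappa(\phi)\ge k\}\asymp\frac{k+1}{g}.
\end{equation}
For $0\le k\le 2g$, the corresponding quantity for the curve graph is
$$L(k,g)=\inf\{\ell(\phi)\mid \phi\in\Mod(\varSigma_g)\text{ pseudo-Anosov},\ \kappa(\phi)\ge k\}.$$
Our subject is the following question, which goes back to the work of Baik, Kin, Shin and Wu and of Baik, Kim and Wu.

\begin{ques}[cf. \cite{BKSW,BKW}]\label{ques_main}
What is the order of $L(k,g)$? Is it $(k+1)/g^2$?
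\end{ques}

\noindent
To our knowledge, the best bounds so far are those of \cite{BKW}: there are $C_1,C_2>0$ such that
$$\frac{C_1}{g(2g-k+1)}\le L(k,g)\le C_2\,\frac{k+1}{g\log g}.$$
One also has $L(k,g)\le L(2g,g)\asymp 1/g$. For $k$ near $\sqrt g$, and likewise for $k=g$, these estimates allow any order between $1/g^2$ and $1/g$.

\subsection{Thurston norm and fibered $3$-manifolds}\label{subsection_fibered}

Let $M$ be a closed oriented hyperbolic $3$-manifold. We use three facts about its fibrations over the circle.
\begin{enumerate}
\item[(F1)] The classes in $H^1(M;\Z)$ that come from fibrations are the integral points of the open cones over certain top dimensional faces of the Thurston norm ball \cite{Thurston1}. We call these cones {\it fibered cones}.
\item[(F2)] On each fibered cone there is a continuous function $\ent$ with $\ent(ta)=\ent(a)/t$ for $t>0$. Its value at a primitive integral class is the entropy of the monodromy \cite{Fried}.
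\item[(F3)] If $\pi:M'\to M$ is a finite cover and $a$ is a rational class in a fibered cone, then $\pi^*a$ lies in a fibered cone and $\ent(\pi^*a)=\ent(a)$.
\end{enumerate}
To see (F3), take $a$ primitive and write $\pi^*a=ja'$ with $a'$ primitive. The monodromy of $a'$ is a lift of the $j$th power of the monodromy of $a$.

Thus one manifold carries pseudo-Anosovs on surfaces of many genera. Kin, Kojima and Takasawa \cite{KKT} exploit this for the minimal dilatation problem. They work with a few fixed parent manifolds, all obtained from the magic manifold. For each $g$ they select a class of genus $g$ close to a preferred ray, and a congruence condition on $g$ decides which parent is used. We follow the same plan for Question~\ref{ques_main}. Since the Betti number has to grow with $k$, the parents are used together with their cyclic covers.

\subsection{Main results}

The answer to Question~\ref{ques_main} is affirmative.

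\begin{thm}\label{thm_main}
There is a constant $C$ such that, for all $g\ge2$ and $0\le k\le 2g$,
$$\frac1{30000}\cdot\frac{k+1}{g^2}\le L(k,g)\le C\,\frac{k+1}{g^2}.$$
\end{thm}

Each of the two inequalities follows from a more precise statement. Let $\hg(M)$ denote the Heegaard genus of $M$.

\begin{thm}\label{thm_lower}
Every pseudo-Anosov $\phi\in\Mod(\varSigma_g)$, $g\ge 2$, satisfies
$$\ell(\phi)\ge\frac{\hg(\T(\phi))-1}{15000\,(g-1)^2}.$$
\end{thm}

\begin{thm}\label{thm_upper}
There are closed hyperbolic $3$-manifolds $N_0$, $N_1$ and a constant $C$ with the following property. For all $g\ge2$ and $0\le k\le2g$, there is a pseudo-Anosov $\phi\in\Mod(\varSigma_g)$ such that $\T(\phi)$ is a cyclic cover of $N_0$ or $N_1$, and
$$\kappa(\phi)\ge k,\qquad \ell(\phi)\le C\,\frac{k+1}{g^2},\qquad \ent(\phi)\le C\,\frac{k+1}{g}.$$
\end{thm}

\noindent
By (\ref{eq_ALM}), one mapping class is therefore optimal up to constants on the curve graph and on Teichm\"uller space at once. Theorem~\ref{thm_lower} also covers other measures of the size of the mapping torus.

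\begin{cor}\label{cor_variants}
The inequalities of Theorem~\ref{thm_main} remain true, with the same constants, if the condition $\kappa(\phi)\ge k$ in the definition of $L(k,g)$ is replaced by any one of the following.
\begin{enumerate}
\item[(1)] $\phi$ fixes a $k$-dimensional subspace of $H_1(\varSigma_g;\mathbb F)$, where $\mathbb F$ is a given field.
\item[(2)] $\pi_1(\T(\phi))$ has rank at least $k+1$.
\item[(3)] $\hg(\T(\phi))\ge k+1$.
\end{enumerate}
\end{cor}

\subsection{Idea of proofs and a question}

For Theorem~\ref{thm_upper}, we start from a pseudo-Anosov whose lift to a $d$-fold cyclic cover fixes at least $2d$ dimensions of homology, for every $d$. We then change the fibration of the lifted mapping torus, which does not change its Betti number. The new fiber is a necklace of about $dm$ handles. Every $m$ iterates of the new monodromy spread a curve over a bounded number of further handles. So the translation length is at most of order $1/(dm^2)$, and this is $k/g^2$ when $d\asymp k$ and $dm\asymp g$.

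The remaining point is to obtain every genus. We take $m$ prime and use two parents. The first gives the genera with $m\mid g-1$, and the second gives all the others. The description of the fibers as quotients of one infinite cyclic cover is due to McMullen \cite[\S10]{McMullen}. It was applied to the curve graph by Kin and Shin \cite{KS} and by Baik, Shin and Wu \cite{BSW}. The upper bound in (\ref{eq_ALM}) is also proved by changing the fibration of a manifold with large Betti number.

For Theorem~\ref{thm_lower}, we use the transition graph $D$ of a Markov partition with $O(g)$ rectangles. The translation length is at least of the order of the reciprocal of the exponent of $D$. This step is a form of the nesting argument of \cite{MM,GT}. The new ingredient is the least number $\tau(D)$ of vertices needed to meet every directed cycle. We show that $\tau(D)+1$ bounds the Heegaard genus, and we combine this with the following statement.

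\begin{prop}\label{prop_exponent}
Let $D$ be a primitive directed graph with $n\ge2$ vertices. For every integer $t\ge 23n^2/\tau(D)-1$, each vertex is joined to each vertex by a directed walk of length exactly $t$.
\end{prop}

\noindent
Here {\it primitive} means that some power of the adjacency matrix is positive, and loops count as cycles. The {\it exponent} is the least such power. Wielandt's classical bound for it is $(n-1)^2+1$ \cite{Wielandt}, and the proposition gains a factor of order $\tau(D)$.

We have not tried to optimize the constants, and we do not know the answer to the following.

\begin{ques}
For $0<t\le2$, does $g\,L(\lfloor tg\rfloor,g)$ converge as $g\to\infty$?
\end{ques}

\subsection{Organization of the paper}

Section~\ref{section_manifolds} constructs $N_0$ and $N_1$ and describes fibrations on their cyclic covers. Section~\ref{section_Markov} relates Markov partitions to translation length and to Heegaard genus. The main results are proved in Section~\ref{section_proofs}, and Section~\ref{section_remarks} contains two remarks.

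\section{Two fibered $3$-manifolds}\label{section_manifolds}

\subsection{Infinite cyclic covers and flux}

Take the cylinder $\R\times(\R/\Z)$ with coordinates $(x,y)$. To {\it attach a handle} at a point is to replace the disk of radius $1/10$ about it by a one-holed torus. Let $\widetilde S_0$ be obtained by attaching handles at the points $(i+\frac12,0)$, $i\in\Z$. Let $\widetilde S_1$ be obtained by attaching handles at these points and also at the points $(i+\frac12,\frac12)$.

Fix $e\in\{0,1\}$. The translation $(x,y)\mapsto(x+1,y)$ extends to a homeomorphism $h$ of $\widetilde S_e$, and $S_e=\widetilde S_e/\langle h\rangle$ is a closed surface of genus $2+e$. We extend the coordinate $x$ over the handles to a continuous function $\rho:\widetilde S_e\to\R$. We do so in such a way that $\rho\circ h=\rho+1$ and $\rho^{-1}(i)$ is the circle $\gamma_i=\{x=i\}$ for each $i\in\Z$.

A {\it cut} is a simple closed curve in $\widetilde S_e$ which separates the two ends. Given cuts $\delta$ and $\delta'$, choose a cut $\delta^+$ lying beyond both in the direction of increasing $\rho$. Put
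$$\nu(\delta,\delta')=(\text{genus between $\delta$ and $\delta^+$})-(\text{genus between $\delta'$ and $\delta^+$}).$$
This does not depend on $\delta^+$. It satisfies $\nu(\delta,\delta'')=\nu(\delta,\delta')+\nu(\delta',\delta'')$, and it is invariant under homeomorphisms that fix each end. For such a homeomorphism $u$, it follows that
$$\flux(u)=\nu(\delta,u(\delta))$$
is independent of $\delta$, and that $\flux$ is a homomorphism to $\Z$. This invariant is familiar from the study of handle shifts; see \cite{APV}. Clearly $\flux(h)=1+e$, and a compactly supported homeomorphism has flux $0$.

\subsection{The monodromies}

Suppose that $\tilde f_e$ is a homeomorphism of $\widetilde S_e$ commuting with $h$. For $d\ge1$, it induces a homeomorphism $f_{e,d}$ of the closed surface $S_{e,d}=\widetilde S_e/\langle h^d\rangle$, which has genus $(1+e)d+1$. We write $f_e=f_{e,1}$.

\begin{lem}\label{lem_parents}
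For $e\in\{0,1\}$, there is an orientation preserving homeomorphism $\tilde f_e$ of $\widetilde S_e$ which commutes with $h$ and has the following properties.
\begin{enumerate}
\item[(1)] The mapping class of $f_e$ is pseudo-Anosov.
\item[(2)] $\flux(\tilde f_e)=e$.
\item[(3)] For every $d\ge1$, the map $f_{0,d}$ acts trivially on homology, and $\kappa(f_{1,d})\ge 2d$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $a\subset S_e$ be the boundary of a handle. The Torelli group of $S_e$ contains a pseudo-Anosov \cite{Thurston2}. Let $b$ be the image of $a$ under a power of it so high that $d_{\mathcal C}(a,b)\ge3$. Then $a$ and $b$ fill $S_e$, so the product of Dehn twists $\varphi=T_aT_b^{-1}$ is pseudo-Anosov \cite{Thurston2}.

Each of $a$ and $b$ bounds a one-holed torus on which the homomorphism $H_1(S_e)\to\Z$ defining $\widetilde S_e$ vanishes. These tori therefore lift homeomorphically to $\widetilde S_e$ and to every $S_{e,d}$. Let $\widetilde T_a$ and $\widetilde T_b$ be the simultaneous twists about all lifts of $a$ and of $b$ respectively, and put $\tilde\varphi=\widetilde T_a\widetilde T_b^{-1}$. This map commutes with $h$. On $S_{e,d}$ it induces a product of twists about separating curves, which acts trivially on homology.

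Only finitely many of the twisting annuli meet $\gamma_0$. So $\widetilde T_a$ agrees on $\gamma_0$ with a compactly supported homeomorphism, and the same holds for $\widetilde T_b$. Hence $\flux(\tilde\varphi)=0$. For $e=0$ we take $\tilde f_0=\tilde\varphi$.

Now let $e=1$. Choose a continuous function $\zeta:\R/\Z\to[0,1]$ equal to $0$ on $[-\frac18,\frac18]$, equal to $1$ on $[\frac38,\frac58]$, and affine on the two remaining arcs. The shear $(x,y)\mapsto(x+\zeta(y),y)$ extends to a homeomorphism $\tilde s$ of $\widetilde S_1$, which is the identity on the handles at $y=0$ and is $h$ on the handles at $y=\frac12$. It commutes with $h$. There are two handles between $\gamma_{-1}$ and $\gamma_0$, and three between $\gamma_{-1}$ and $\tilde s(\gamma_0)$. Thus $\flux(\tilde s)=1$. The induced map $s$ of $S_1$ is a product of opposite twists about two disjoint, non-isotopic curves. So $s^2$ is reducible and has infinite order.

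We claim that $\varphi^js$ is pseudo-Anosov for large $j$. Let $\varphi^+$ and $\varphi^-$ be the attracting and repelling points of $\varphi$ in the Gromov boundary of the curve graph. They have the same stabilizer in $\Mod(S_1)$, and it contains $\langle\varphi\rangle$ with finite index \cite{McCarthy}. Suppose that $s(\varphi^+)=\varphi^-$. Then $s\varphi s^{-1}$ fixes $\varphi^-$, and hence also $\varphi^+$. Its only fixed points are $s(\varphi^{\pm})$, so $s(\varphi^-)=\varphi^+$. Then $s^2$ lies in the stabilizer, which is impossible. Therefore $s^{-1}(\varphi^-)\ne\varphi^+$.

Fix a curve $o$. As $j\to\infty$, the curves $\varphi^js(o)$ and $(\varphi^js)^{-1}(o)$ converge to the distinct points $\varphi^+$ and $s^{-1}(\varphi^-)$. So their Gromov product at $o$ stays bounded, while their distance from $o$ tends to infinity. In a hyperbolic space this forces $\varphi^js$ to have positive translation length for large $j$. The claim follows.

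For such a $j$, take $\tilde f_1=\tilde\varphi^j\tilde s$. Then (1) and (2) hold. On $H_1(S_{1,d})$ the map $f_{1,d}$ acts in the same way as the map induced by $\tilde s$. The latter is the identity on $d$ disjoint one-holed tori, which gives (3).
\end{proof}

We fix these maps and set
$$N_e=\T(f_e),\qquad N_{e,d}=\T(f_{e,d}).$$
The manifold $N_e$ is hyperbolic \cite{Thurston3}, and $N_{e,d}$ is a $d$-fold cyclic cover of it.

\subsection{Fibrations on the cyclic covers}

We recall that if a homeomorphism of a closed surface has infinite order, then all lifts of all its powers to the universal cover form a group isomorphic to the fundamental group of its mapping torus.

The group $\Lambda=\langle h,\tilde f_e\rangle$ is free abelian of rank $2$. The lifts of its elements to the universal cover of $\widetilde S_e$ form the group $\pi_1(N_e)$, which therefore maps onto $\Lambda$. The preimage of $\Lambda_d=\langle h^d,\tilde f_e\rangle$ is $\pi_1(N_{e,d})$. Define $\psi,\sigma\in H^1(N_e;\Z)$ by
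$$\psi(h^i\tilde f_e^{\,j})=i,\qquad \sigma(h^i\tilde f_e^{\,j})=j.$$
The class $\sigma$ comes from the fibration with fiber $S_e$.

We now fix an integer $c\ge1$ so large that, for both values of $e$,
\begin{gather}
|\rho\circ\tilde f_e-\rho|\le c,\label{eq_c1}\\
\sigma+t\psi\text{ lies in a fibered cone and }\ent(\sigma+t\psi)\le c\quad\text{for }|t|\le\tfrac1{2c}.\label{eq_c2}
\end{gather}
The function in (\ref{eq_c1}) is bounded because it is $h$-invariant, and (\ref{eq_c2}) can be arranged by (F1) and (F2).

\begin{prop}\label{prop_refiber}
Let $e\in\{0,1\}$. Let $d,m\ge1$ and $r\ge0$ be integers such that
$$\gcd(m,r)=1,\qquad dm\ge16c,\qquad 2cr\le dm,$$
and put $g=1+(1+e)dm+er$. Then there is a pseudo-Anosov $\phi\in\Mod(\varSigma_g)$ with $\T(\phi)$ homeomorphic to $N_{e,d}$, such that
$$\kappa(\phi)=\kappa(f_{e,d}),\qquad \ell(\phi)\le\frac{32c}{dm^2},\qquad \ent(\phi)\le\frac cm.$$
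\end{prop}

\begin{proof}
We write $\tilde f=\tilde f_e$ and $\widetilde S=\widetilde S_e$. Choose integers $i,j$ with $mj-ri=1$, and put
$$w=h^{dm}\tilde f^{\,r},\qquad u=h^{di}\tilde f^{\,j}.$$
Then $\{w,u\}$ is a basis of $\Lambda_d$, and $u^m=w^i\tilde f$.

{\it The fiber.} By (\ref{eq_c1}),
\begin{equation}\label{eq_w}
\rho\circ w\ge\rho+dm-cr\ge\rho+\tfrac{dm}{2}.
\end{equation}
So $\langle w\rangle$ acts freely and properly discontinuously, and the region between $\gamma_0$ and $w(\gamma_0)$ is a fundamental domain. This region has genus $\flux(w)=(1+e)dm+er$. Hence $\varSigma=\widetilde S/\langle w\rangle$ is a closed oriented surface of genus $g$.

{\it The monodromy.} The map $u$ induces a homeomorphism of $\varSigma$ of infinite order. Let $\phi$ be its mapping class. The lifts of the powers of this homeomorphism to the universal cover are exactly the lifts of the elements of $\Lambda_d$. Thus $\pi_1(\T(\phi))\cong\pi_1(N_{e,d})$. This group contains no $\Z^2$, so $\phi$ is neither periodic nor reducible, and hence it is pseudo-Anosov. By Mostow rigidity $\T(\phi)$ is homeomorphic to $N_{e,d}$. Comparing Betti numbers gives $\kappa(\phi)=\kappa(f_{e,d})$.

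{\it The translation length.} Put $q=\lfloor dm/(8c)\rfloor$, so that $q\ge dm/(16c)$. Put $l=\lfloor dm/8\rfloor+1$. By (\ref{eq_c1}) we have $|\rho|\le cq\le dm/8$ on both $\gamma_0$ and $\tilde f^{\,q}(\gamma_0)$. So both curves are disjoint from $\gamma_l$. All three cuts lie in
$$X=\rho^{-1}\bigl([-\tfrac{dm}{8},\tfrac{dm}{8}+1]\bigr).$$
Since $dm/4+1<dm/2$, the inequality (\ref{eq_w}) shows that $X$ embeds in $\varSigma$. A cut in $X$ and its image under $w$ bound a connected fundamental domain. So each of the three cuts projects to a nonseparating simple closed curve.

The class $\phi^m$ is induced by $\tilde f$, because $u^m=w^i\tilde f$. If $\gamma$ is the image of $\gamma_0$, we conclude that $d_{\mathcal C}(\gamma,\phi^{mq}(\gamma))\le2$. Therefore $\ell(\phi)\le 2/(mq)\le 32c/(dm^2)$.

{\it The entropy.} The rational class $v=m(\sigma-\frac{r}{dm}\psi)$ satisfies $v(w)=0$ and $v(u)=1$. Its pullback to $N_{e,d}$ is therefore the primitive integral class with kernel $\pi_1(\varSigma)$, and the corresponding monodromy is $\phi^{\pm1}$. By (F2), (F3) and (\ref{eq_c2}), we get $\ent(\phi)=\ent(v)\le c/m$.
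\end{proof}

\section{Markov partitions}\label{section_Markov}

In this section $\Phi$ is a pseudo-Anosov homeomorphism of $\varSigma=\varSigma_g$, with mapping class $\phi$ and dilatation $\lambda$. We give $\varSigma$ the singular Euclidean metric in which $\Phi$ stretches horizontal lengths by $\lambda$ and shrinks vertical lengths by $\lambda^{-1}$. The cone angles are at least $3\pi$, so the metric is locally CAT(0). No horizontal or vertical segment joins two singular points, no leaf is closed, every infinite half-leaf is dense, and $\Phi$ is topologically mixing. We refer to \cite{FLP} for these facts.

\subsection{A partition with few rectangles}

Markov partitions with $O(g)$ rectangles are standard; see \cite{FLP,FLM2}. We give a construction because we need some of its details.

A {\it separatrix} is a half-leaf starting at a singular point. Let $P$ be the number of horizontal separatrices, which equals the number of vertical ones. The numbers $p\ge3$ of prongs at the singular points satisfy $\sum(p-2)=4g-4$. Hence $6\le P\le12(g-1)$.

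Choose $\epsilon>0$ so that, on each horizontal separatrix, the point at distance $\epsilon$ from the start lies on no vertical separatrix. This excludes only countably many $\epsilon$. We define three sets.
\begin{itemize}
\item $J_0$ is the union of the initial segments of length $\epsilon$ of the horizontal separatrices.
\item $K$ is the union of the initial segments of the vertical separatrices, each stopped when it first returns to $J_0$.
\item $J$ is obtained by prolonging each segment of $J_0$ beyond its endpoint until it next meets $K$.
\end{itemize}
The set $K$ is a disjoint union of trees, each containing one singular point. Away from the singular points, $J$ and $K$ meet in exactly $2P$ points. Each of them is a T-junction, where one segment ends on the interior of another.

\begin{lem}\label{lem_partition}
\
\begin{enumerate}
\item[(1)] $\Phi(K)\subset K$ and $\Phi^{-1}(J)\subset J$.
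\item[(2)] $\varSigma\setminus(J\cup K)$ consists of $n$ open Euclidean rectangles, where $9\le n\le18(g-1)$. Each right-angled sector between separatrices at a singular point is a corner of a rectangle.
\item[(3)] For a rectangle $R$ and $j\ge1$, the set $K$ cuts $\Phi^j(R)$ into strips. Each strip has the full height of $\Phi^j(R)$, lies in a rectangle $R'$, and has the full width of $R'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The image of a segment of $K$ is an initial segment of a vertical separatrix. Its interior misses $\Phi(J_0)\supset J_0$, so it lies in $K$.

Parametrize the horizontal separatrices by length, and take a segment of $J$ of length $t$. Its part with parameters in $[\epsilon,t)$ misses $K$. The preimage of this part has parameters in $[\epsilon/\lambda,t/\lambda)$ and misses $\Phi^{-1}(K)\supset K$. The segment of $J$ on that separatrix ends on $K$, at a parameter $t'>\epsilon$. Hence $t'\ge t/\lambda$, as required.

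(2) The metric completion of a complementary region is a flat surface with geodesic boundary, apart from convex right-angled corners. Every boundary component has a corner, since there is no closed leaf. By the Gauss--Bonnet formula, the region is a disk with four corners, and hence a rectangle. There are $2P$ corners at the singular points and $4P$ at the T-junctions. So $n=3P/2$.

(3) By (1), the open rectangle $\Phi^j(R)$ misses $J$ and has its vertical sides in $K$. The segments of $K$ end on $J$, so those which enter $\Phi^j(R)$ cross it from top to bottom. Each resulting strip misses $J\cup K$ and has its vertical sides in $K$. The claim follows.
\end{proof}

The sides of a rectangle $R$ always mean the sides of its metric completion $\overline R$. Let $A_{RR'}$ be the number of strips of $\Phi(R)$ in $R'$. Then $\Phi^j(R)$ has $(A^j)_{RR'}$ strips in $R'$. Since $\Phi$ is mixing, the matrix $A$ is primitive. Let $D$ be the directed graph whose vertices are the rectangles, with an edge $R\to R'$ whenever $A_{RR'}>0$.

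\subsection{Translation length}

\begin{lem}\label{lem_nesting}
If $E\ge1$ and all entries of $A^E$ are positive, then $\ell(\phi)\ge\frac{1}{2E}$.
\end{lem}

\begin{proof}
A closed geodesic {\it crosses $R$ horizontally} if it contains a straight segment with interior in $R$ and with one endpoint on each vertical side of $R$. Crossing {\it vertically} is defined in the same way with the horizontal sides. Let $\mathcal H$ be the set of vertices of the curve graph having a geodesic representative which crosses some rectangle horizontally. Define $\mathcal V$ likewise for vertical crossings. Note that $\Phi$ takes geodesics to geodesics.

{\it Step 1: every curve lies in $\mathcal H\cup\mathcal V$.} Every curve has a geodesic representative through a singular point. Indeed, a representative with no singular point lies in a flat cylinder and can be pushed to its boundary. Such a representative contains a segment joining singular points, which is neither horizontal nor vertical. By Lemma~\ref{lem_partition}(2), this segment enters a rectangle at a corner. It continues until it reaches the opposite vertical side or the opposite horizontal side.

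{\it Step 2: $\mathcal H$ is nonempty and does not contain every curve.} The geodesic representatives of a curve $\alpha$ all have the same length. For large $j$, the total horizontal length of each representative of $\phi^{-j}(\alpha)$ is therefore less than the width of every rectangle. So $\phi^{-j}(\alpha)\notin\mathcal H$. In the same way $\phi^j(\alpha)\notin\mathcal V$ for large $j$, and then $\phi^j(\alpha)\in\mathcal H$.

{\it Step 3: if $\alpha\in\mathcal H$ and $\beta\in\mathcal V$, then $\phi^{2E}(\alpha)$ and $\beta$ intersect essentially.} Suppose that a representative $\alpha^*$ crosses $R$ horizontally, and that a representative $\beta^*$ crosses $R'$ vertically along a segment $b$. All entries of $A^{2E}$ are at least $n\ge3$. So $\Phi^{2E}(R)$ has a strip in $R'$ which is neither the highest nor the lowest one. The geodesic $\Phi^{2E}(\alpha^*)$ crosses this strip along a segment $a$, which joins the vertical sides of $R'$ and misses its horizontal sides.

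The segment $a$ separates the two endpoints of $b$ in $\overline{R'}$. Hence $a$ and $b$ meet at an interior point of $R'$. They do not lie on one line, since $b$ reaches the horizontal sides and $a$ does not. So they cross transversally at a nonsingular point.

Take lifts of the two geodesics through a lift of this point. The universal cover is CAT(0), so the two lines meet only there. The distance to the first line is a convex function on the second, and so it tends to infinity in both directions. The two halves of the second line lie on opposite sides of the first. Thus the endpoints of the lines are linked on the circle at infinity, which proves the claim.

{\it Conclusion.} By Steps 1 and 3, every curve within distance $1$ of $\phi^{2E}(\mathcal H)$ lies in $\mathcal H$. By induction, every curve within distance $j$ of $\phi^{2Ej}(\mathcal H)$ lies in $\mathcal H$. Choose $\alpha\in\mathcal H$ and $\beta\notin\mathcal H$ by Step 2. Then $d_{\mathcal C}(\phi^{2Ej}(\alpha),\beta)>j$ for all $j\ge1$, and the lemma follows.
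\end{proof}

\subsection{Heegaard genus}

\begin{lem}\label{lem_Heegaard}
If a set $F$ of vertices meets every directed cycle of $D$, then $\hg(\T(\phi))\le |F|+1$.
\end{lem}

\begin{proof}
We construct a Heegaard splitting with one handle for each rectangle, and then cancel the handles of the rectangles outside $F$.

Let $I_R$ be the horizontal arc across the middle of $R$. Choose a closed horizontal band $B_R\subset\overline R$ of full width which misses the horizontal sides. We take it large enough to contain $I_R$ and all the arcs in which the sets $\Phi(I_{R'})$ cross $R$. Put $G=K\cup\bigcup_R B_R$.

We first check that the components of $\varSigma\setminus G$ are open disks. Call the two components of $R\setminus B_R$ {\it margins}. Each margin lies along one side of one segment of $J$. Fix such a segment, and suppose that it has $p$ margins on one side and $p'$ on the other. The set $K$ meets its interior in $(p-1)+(p'-1)$ points, and so divides it into $p+p'-1$ open arcs. Each arc joins two margins on opposite sides, and consecutive arcs have a margin in common. These $p+p'$ margins are therefore glued in the pattern of a tree, and they form a disk.

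Write $M=\T(\phi)=\varSigma\times[0,1]/(x,1)\sim(\Phi(x),0)$, and let $\widehat K$ be the image of $K\times[0,1]$. Since $\Phi(K)\subset K$, this is a union of annuli, one for each orbit of vertical separatrices. Each annulus has one boundary component attached to a closed orbit through singular points, and its other boundary component is free. So a regular neighborhood $V$ of $\widehat K$ is a disjoint union of solid tori. A regular neighborhood $H$ of $\widehat K\cup(G\times\{0\})$ is obtained from $V$ by attaching one $1$-handle $\eta_R$ for each band $B_R$.

Let $H'$ be the closure of $M\setminus H$. It meets the fiber $\varSigma\times\{0\}$ in disks. Cutting $H'$ along them gives the product of an interval with the complement in $\varSigma$ of an open neighborhood of $K$. This complement is a connected surface with boundary, so $H'$ is a handlebody. In particular $H$ is connected.

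The square $I_R\times[0,1]$ has its interior outside $\widehat K\cup(G\times\{0\})$ and its boundary inside this set. It therefore gives a properly embedded disk $Q_R\subset H'$, and these disks are pairwise disjoint. The bottom of the square runs once over $\eta_R$. Its two sides lie in $\widehat K$. Its top is $\Phi(I_R)$, which runs $A_{RR'}$ times over $\eta_{R'}$.

The vertices outside $F$ span no directed cycle. So we can list them as $R_1,\dots,R_N$ in such a way that $A_{R_iR_j}=0$ whenever $j\ge i$. Then $\partial Q_{R_i}$ runs exactly once over $\eta_{R_i}$, and it misses $\eta_{R_j}$ for $j>i$. Put
$$H_0=V\cup\bigcup_{R\in F}\eta_R,\qquad H_i=H_{i-1}\cup\eta_{R_i}\cup(\text{a $2$-handle with core }Q_{R_i}).$$
At each stage the two new handles cancel, so $H_N$ is homeomorphic to $H_0$.

The manifold $H_N$ is connected, since it is $H$ with $2$-handles attached. Hence it is a handlebody with Euler characteristic $-|F|$, that is, of genus $|F|+1$. Its complement is $H'$ cut along disjoint disks, which is a union of handlebodies. This complement has connected boundary, so it is a single handlebody. We have found a Heegaard splitting of genus $|F|+1$.
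\end{proof}

\section{Proofs of main results}\label{section_proofs}

\subsection{Proof of Proposition~\ref{prop_exponent}}

We need a lemma on sums of integers. It is a version of a bound of Erd\H os and Graham \cite{EG} for the Frobenius problem, and we follow their use of Kneser's theorem.

\begin{lem}\label{lem_sums}
Let $B$ be a finite set of positive integers with greatest common divisor $1$ and largest element $b$. Put $j=\lceil 2b/|B|\rceil$. Then every integer $t\ge jb$ is a sum of elements of $B$.
\end{lem}

\begin{proof}
The image $\overline B$ of $B$ in $\Z/b$ has $|B|$ elements, contains $0$, and generates $\Z/b$. Let $j\overline B$ be the set of sums of $j$ elements of $\overline B$, and let $U$ be the subgroup of translations preserving $j\overline B$. Kneser's theorem \cite{Kneser} (see \cite[Chapter 4]{Nathanson}) states that
$$|j\overline B|\ge j|\overline B+U|-(j-1)|U|.$$
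Suppose that $U\ne\Z/b$. Then $\overline B$ meets at least two cosets of $U$, so $|\overline B+U|-|U|\ge|\overline B+U|/2\ge|B|/2$. This gives $|j\overline B|>j|B|/2\ge b$, which is absurd.

Hence $j\overline B=\Z/b$. Every residue class modulo $b$ thus contains a sum of elements of $B$ which is at most $jb$. Adding copies of $b$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_exponent}]
Write $\tau=\tau(D)$, so that $1\le\tau\le n$. Fix a vertex $v$, and let $W_t$ be the set of endpoints of the walks of length exactly $t$ starting at $v$.

For $t\ge n-1$, the set $W_t$ meets every directed cycle. Indeed, one can reach the cycle from $v$ in at most $n-1$ steps and spend the remaining steps going around it. Hence $|W_t|\ge\tau$.

Summing over the $n$ values $t=n-1,\dots,2n-2$, we find a vertex $v'$ which lies in at least $\tau$ of these sets $W_t$. Follow the corresponding walks by one fixed walk from $v'$ to $v$ of length at most $n-1$. This gives closed walks at $v$ of $\tau$ different lengths, all between $1$ and $3n$.

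Let $B$ be the set of all lengths between $1$ and $3n$ of closed walks at $v$. We have shown that $|B|\ge\tau$. Given a simple cycle, we can walk from $v$ to it and back, with or without going once around it. So its length is a difference of two elements of $B\cup\{0\}$. The lengths of the simple cycles of a primitive graph have greatest common divisor $1$, and hence so does $B$.

By Lemma~\ref{lem_sums}, there is a closed walk at $v$ of every length at least $3n(6n/\tau+1)$. Any vertex can be joined to $v$, and $v$ to any vertex, in at most $n-1$ steps. So any two vertices are joined by a walk of every length at least
$$\frac{18n^2}{\tau}+5n-2.$$
Since $n\le n^2/\tau$, this number is less than $23n^2/\tau-1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_lower}}

Let $D$, $A$ and $n\le18(g-1)$ be as in Section~\ref{section_Markov}, and put $E=\lfloor 23n^2/\tau(D)\rfloor$. By Proposition~\ref{prop_exponent}, all entries of $A^E$ are positive. Lemmas~\ref{lem_nesting} and \ref{lem_Heegaard} now give
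$$\ell(\phi)\ge\frac1{2E}\ge\frac{\tau(D)}{46\cdot18^2\,(g-1)^2}\ge\frac{\hg(\T(\phi))-1}{14904\,(g-1)^2}.$$
This proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm_upper}}

Let $c$ be the constant fixed in Section~\ref{section_manifolds}, and put $k'=\max\{k,16c\}$. Then $k'\le16c(k+1)$ and $g-1\ge g/2$. It is therefore enough to find $\phi$ with $\kappa(\phi)\ge k$ and $\T(\phi)\cong N_{e,d}$ for some $e$ and $d$, such that $\ell(\phi)$ and $\ent(\phi)$ are at most universal multiples of $k'/(g-1)^2$ and $k'/(g-1)$ respectively.

\medskip\noindent
{\it Case 1: $g-1\ge8k'$.} By Bertrand's postulate there is a prime $m$ with
$$\frac{g-1}{4k'}<m\le\frac{g-1}{2k'}.$$
We choose the parent according to the residue of $g$ modulo $m$.
\begin{itemize}
\item If $g\equiv1\pmod m$, take $e=0$, $d=(g-1)/m$ and $r=1$.
\item If $g\not\equiv1\pmod m$, take $e=1$ and write $g-1=2dm+r$ with $0<r<2m$. Then $m$ does not divide $r$.
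\end{itemize}
In both cases $g=1+(1+e)dm+er$ and $\gcd(m,r)=1$. Moreover
$$d\ge k'\ge16c,\qquad dm\ge\frac{g-1}{4},\qquad 2cr\le4cm\le dm.$$
So Proposition~\ref{prop_refiber} gives a pseudo-Anosov $\phi\in\Mod(\varSigma_g)$. By Lemma~\ref{lem_parents}(3), it has $\kappa(\phi)\ge2d\ge k$. Furthermore
$$\ell(\phi)\le\frac{32c}{dm\cdot m}\le\frac{512\,ck'}{(g-1)^2},\qquad \ent(\phi)\le\frac cm\le\frac{4ck'}{g-1}.$$

\noindent
{\it Case 2: $16c\le g-1<8k'$.} Apply Proposition~\ref{prop_refiber} with $(e,d,m,r)=(0,g-1,1,0)$. By Lemma~\ref{lem_parents}(3) we have $\kappa(\phi)=2g\ge k$, and
$$\ell(\phi)\le\frac{32c}{g-1}\le\frac{256\,ck'}{(g-1)^2},\qquad \ent(\phi)\le c\le\frac{8ck'}{g-1}.$$

\noindent
{\it Case 3: $g-1<16c$.} Let $\phi$ be the class of $f_{0,g-1}$. It is pseudo-Anosov because it is a lift of $f_0$, and $\kappa(\phi)=2g$. Only finitely many mapping classes arise here, so the bounds hold once the constant is enlarged. \qed

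\subsection{Proofs of Theorem~\ref{thm_main} and Corollary~\ref{cor_variants}}

Let $\phi$ be pseudo-Anosov and $M=\T(\phi)$. For a field $\mathbb F$, let $\kappa_{\mathbb F}(\phi)$ be the dimension of the subspace of $H_1(\varSigma_g;\mathbb F)$ fixed by $\phi$. Then $\dim H_1(M;\mathbb F)=\kappa_{\mathbb F}(\phi)+1$, and so
$$\kappa(\phi)+1\le\kappa_{\mathbb F}(\phi)+1\le\operatorname{rank}\pi_1(M)\le\hg(M).$$
The examples of Theorem~\ref{thm_upper} thus satisfy $\kappa(\phi)\ge k$ and all three conditions of Corollary~\ref{cor_variants}. This gives the upper bounds.

Conversely, each of these four conditions implies $\hg(M)\ge k+1$. Also $\hg(M)\ge2$, because $\pi_1(M)$ is not cyclic. Hence $\hg(M)-1\ge\max\{k,1\}\ge(k+1)/2$, and Theorem~\ref{thm_lower} gives the lower bounds. \qed

\section{Remarks}\label{section_remarks}

\begin{rem}
{\rm The two parents play complementary roles. In Proposition~\ref{prop_refiber}, the manifold $N_0$ only produces genera with $m\mid g-1$, and $N_1$ only produces genera with $\gcd(m,g-1)=1$. For suitable $g$ and $k$, either condition alone fails for every $m$ of order $g/k$. The first fails if $g-1$ is prime and $1\ll k\ll g$. The second fails if $g/k$ is large and $g-1$ is divisible by all primes up to a large multiple of $g/k$. A prime $m$ always satisfies one of the two.}
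\end{rem}

\begin{rem}
{\rm Proposition~\ref{prop_exponent} is sharp up to its constant. Take $1\le k\le2g$, and let $D$ be the transition graph of the pseudo-Anosov in Theorem~\ref{thm_upper}. It has $n\le18g$ vertices, and $\tau(D)\ge k$ by Lemma~\ref{lem_Heegaard}. By Lemma~\ref{lem_nesting}, its exponent is at least $g^2/(4Ck)$, which is at least a constant multiple of $n^2/\tau(D)$.}
\end{rem}

\begin{thebibliography}{99}

\bibitem{ALM} I. Agol, C. J. Leininger and D. Margalit, {\it Pseudo-Anosov stretch factors and homology of mapping tori}, J. Lond. Math. Soc. (2) 93 (2016).

\bibitem{APV} J. Aramayona, P. Patel and N. G. Vlamis, {\it The first integral cohomology of pure mapping class groups}, Int. Math. Res. Not. (2020).

\bibitem{BKW} H. Baik, D. M. Kim and C. Wu, {\it Minimal asymptotic translation lengths on curve complexes and homology of mapping tori}, arXiv:2107.09018.

\bibitem{BKSW} H. Baik, E. Kin, H. Shin and C. Wu, {\it Asymptotic translation lengths and normal generation for pseudo-Anosov monodromies of fibered $3$-manifolds}, Algebr. Geom. Topol. 23 (2023).

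\bibitem{BS} H. Baik and H. Shin, {\it Minimal asymptotic translation lengths of Torelli groups and pure braid groups on the curve graph}, Int. Math. Res. Not. (2020).

\bibitem{BSW} H. Baik, H. Shin and C. Wu, {\it An upper bound on the asymptotic translation lengths on the curve graph and fibered faces}, Indiana Univ. Math. J. 70 (2021).

\bibitem{EG} P. Erd\H os and R. L. Graham, {\it On a linear diophantine problem of Frobenius}, Acta Arith. 21 (1972).

\bibitem{FLM1} B. Farb, C. J. Leininger and D. Margalit, {\it The lower central series and pseudo-Anosov dilatations}, Amer. J. Math. 130 (2008).

\bibitem{FLM2} B. Farb, C. J. Leininger and D. Margalit, {\it Small dilatation pseudo-Anosov homeomorphisms and $3$-manifolds}, Adv. Math. 228 (2011).

\bibitem{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, {\it Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem{Fried} D. Fried, {\it Flow equivalence, hyperbolic systems and a new zeta function for flows}, Comment. Math. Helv. 57 (1982).

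\bibitem{GT} V. Gadre and C.-Y. Tsai, {\it Minimal pseudo-Anosov translation lengths on the complex of curves}, Geom. Topol. 15 (2011).

\bibitem{KKT} E. Kin, S. Kojima and M. Takasawa, {\it Minimal dilatations of pseudo-Anosovs generated by the magic $3$-manifold and their asymptotic behavior}, Algebr. Geom. Topol. 13 (2013).

\bibitem{KS} E. Kin and H. Shin, {\it Small asymptotic translation lengths of pseudo-Anosov maps on the curve complex}, Groups Geom. Dyn. 13 (2019).

\bibitem{Kneser} M. Kneser, {\it Absch\"atzung der asymptotischen Dichte von Summenmengen}, Math. Z. 58 (1953).

\bibitem{MM} H. A. Masur and Y. N. Minsky, {\it Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. 138 (1999).

\bibitem{McCarthy} J. D. McCarthy, {\it Normalizers and centralizers of pseudo-Anosov mapping classes}, manuscript (1982). See also N. V. Ivanov, {\it Subgroups of Teichm\"uller modular groups}, Amer. Math. Soc. (1992).

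\bibitem{McMullen} C. T. McMullen, {\it Polynomial invariants for fibered $3$-manifolds and Teichm\"uller geodesics for foliations}, Ann. Sci. \'Ecole Norm. Sup. (4) 33 (2000).

\bibitem{Nathanson} M. B. Nathanson, {\it Additive number theory: inverse problems and the geometry of sumsets}, Graduate Texts in Mathematics 165, Springer (1996).

\bibitem{Penner} R. C. Penner, {\it Bounds on least dilatations}, Proc. Amer. Math. Soc. 113 (1991).

\bibitem{Thurston1} W. P. Thurston, {\it A norm for the homology of $3$-manifolds}, Mem. Amer. Math. Soc. 59 (1986), no. 339.

\bibitem{Thurston2} W. P. Thurston, {\it On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. 19 (1988).

\bibitem{Thurston3} W. P. Thurston, {\it Hyperbolic structures on $3$-manifolds II: Surface groups and $3$-manifolds which fiber over the circle}, arXiv:math/9801045.

\bibitem{Wielandt} H. Wielandt, {\it Unzerlegbare, nicht negative Matrizen}, Math. Z. 52 (1950).

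\end{thebibliography}

\end{document}
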